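\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\Fou}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Supp}{\operatorname{Supp}}
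\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{Tr}}

\begin{document}

\title[The $p$-adic integrability theorem]{An integrability theorem for distributions on $p$-adic spaces and its converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field and let $\xi$ be a complex valued distribution on an $F$-analytic manifold $X$. Since differential operators do not act on $\xi$, it has no characteristic variety in the sense of $D$-modules. Aizenbud proposed the Zariski closure of the wave front set as a substitute, proved a weak form of the integrability theorem for it, and conjectured the full form.

We attach to $\xi$ a sheaf of ideals of $F$-valued analytic functions on $T^*X$ whose zero set is the wave front set, and prove that it is closed under the Poisson bracket. For algebraic $X$ this gives a coisotropic subscheme of $T^*X$ that behaves under group actions and Fourier transform like the Archimedean singular support. We also prove a converse: at a point outside the zero section, the ideals that occur are exactly the conic, involutive ideals that are integrally closed over $F$. The scheme structure is necessary. No reduced singular support with the standard properties is always coisotropic.

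The proofs rest on an exact quantization of $p$-adic Hamiltonian flows, with a trace formula and a Weyl law that have no error terms. As applications we obtain:
\begin{itemize}
\item $p$-adic forms of the propagation of singularities, H\"ormander's bracket criterion and Bernstein's inequality;
\item non-linear symmetries of any distribution that is supported on a hypersurface and has Fourier transform supported on a conic hypersurface.
\end{itemize}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A distribution on a real algebraic manifold $X$ generates a $D$-module. The symbols of the operators that kill the distribution form an ideal of functions on $T^*X$, and the zero set of this ideal is the singular support. By the integrability theorem \cite{SKK,Gab} it is coisotropic. This fact is used in representation theory to control invariant distributions, see for instance \cite{AG}.

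Over a $p$-adic field $F$ no such ideal is at hand, because distributions take values in $\C$ while equations take values in $F$. What one does have is Heifetz's wave front set $WF(\xi)$ \cite{Hef}. Aizenbud \cite{Aiz} defined $SS(\xi)$ to be its Zariski closure. He showed that $SS(\xi)$ behaves correctly with respect to supports, group actions and Fourier transform, and that it is ``weakly coisotropic''. He conjectured that it is coisotropic. The later papers \cite{AD,CHLR,AC} bound the wave front set from above for distributions of algebraic or definable origin. We know of no stronger integrability statement in the literature.

In this paper we construct the missing ideal for an arbitrary distribution and prove three things about it.
\begin{itemize}
\item It is closed under the Poisson bracket.
\item Together with two other natural conditions, this characterizes the ideals that occur.
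\item In contrast with the real case, one cannot pass to reduced varieties, either for $SS(\xi)$ or for any other definition with the standard properties.
\end{itemize}

\subsection{The characteristic ideal}
An $F$-valued function $f$ on $T^*X$ does not act on distributions, but its Hamiltonian flow does. Choose coordinates on $X$ and an additive character $\psi$. For a $1$-jet $y=(x,\eta,s)$ and a large $\lambda\in F$, let $e^\lambda_y$ be the function $u\mapsto\psi(\lambda(s+\eta\cdot(u-x)))$, cut off to the ball of radius about $|\lambda|^{-1/2}$ around $x$. Put $T_\lambda\xi(y)=\xi(e^\lambda_y)$. The Hamiltonian flow of $f$ lifts canonically to the space of $1$-jets.

Let $\cO_z$ be the ring of analytic germs at $z\in T^*X$. We define $I_z(\xi)$ to be the set of $f\in\cO_z$ whose flow preserves the functions $T_\lambda\xi$ near $z$, for all large $\lambda$ and all times $|t|\le\delta$. The neighborhood and $\delta>0$ must not depend on $\lambda$. For $0<\alpha\le1$, allowing only the times $|t|\le\delta|\lambda|^{\alpha-1}$ gives a larger set $I_z^\alpha(\xi)$. Informally, $f\in I^\alpha_z(\xi)$ means that $f$ has size at most $|\lambda|^{-\alpha}$ on the part of $\xi$ of frequency $\lambda$. See Definition \ref{def:I} for details.

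\subsection{Main results}
An ideal $I=(f_1,\dots,f_m)\subset\cO_z$ is \emph{involutive} if $\{I,I\}\subset I$. Let $\bar I$ be the ideal of germs $g$ such that $|g|\le C\max|f_i|$ at the $F$-points near $z$, for some $C$. We call $I$ \emph{integrally closed} (over $F$) if $\bar I=I$.

\begin{maintheorem}[Integrability]\label{A}
Let $F$ be a finite extension of $\Q_p$, let $\xi$ be a distribution on an $F$-analytic manifold $X$, and let $z\in T^*X$. Then $I_z(\xi)$ does not depend on the coordinates. It is an involutive and integrally closed ideal of $\cO_z$, and it is proper if and only if $z\in WF(\xi)$.
\end{maintheorem}

For algebraic $X$, the regular functions that belong to these ideals cut out a closed subscheme $\Ch(\xi)\subset T^*X$. It has all four properties listed in \cite[\S4.2]{Aiz}.

\begin{maintheorem}\label{B}
Let $X$ be a smooth $F$-variety and $\xi\in\Sc^*(X(F))$. Then $SS(\xi)\subset\Ch(\xi)$, and the following hold, the inclusions being inclusions of schemes.
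\begin{enumerate}
\item $\Ch(\xi)$ lies over the Zariski closure of $\Supp\xi$ and projects onto it.
\item If an algebraic group $G$ acts on $X$ with moment map $\mu$, and $\xi$ is $G(F)$-invariant, then $\Ch(\xi)\subset\mu^{-1}(0)$.
\item Let $X=Y\times V$ with $V$ a vector space. If $\xi$ is supported on a closed subvariety $Z$ stable under the homotheties of $V$, then $\Ch(\Fou_V\xi)\subset F_V(T^*X|_Z)$. If $\xi$ is homogeneous along $V$, then $\Ch(\Fou_V\xi)=F_V(\Ch(\xi))$.
\item $\Ch(\xi)$ is coisotropic, that is, its ideal sheaf is closed under the Poisson bracket.
\end{enumerate}
\end{maintheorem}

Here $\Fou_V$ is the partial Fourier transform and $F_V$ is the corresponding isomorphism of cotangent bundles. Outside the zero section, call an ideal \emph{conic} if it is generated by germs that are homogeneous of degree $0$ along the fibers of $T^*X$.

\begin{maintheorem}[The converse]\label{C}
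Let $z\in T^*X$ lie outside the zero section. An ideal of $\cO_z$ equals $I_z(\xi)$ for some distribution $\xi$ if and only if it is conic, involutive and integrally closed.
\end{maintheorem}

Over $\R$, the deep part of the integrability theorem is that involutivity passes to the radical. The next theorem says how much of this survives over $F$.

\begin{maintheorem}\label{D}\leavevmode
\begin{enumerate}
\item Let $\alpha>1/2$. Suppose that the ideal of $SS(\xi)$ lies in $I^\alpha_z(\xi)$ for all $z$ in a Zariski dense subset of $WF(\xi)$. Then $SS(\xi)$ is coisotropic. For $\alpha=1/2$ this is false.
\item There is no rule that assigns to each distribution $\xi$ on each smooth $F$-variety $X$ a reduced closed coisotropic subvariety $S(\xi)\subset T^*X$ such that
\begin{enumerate}
\item $WF(\xi)\subset S(\xi)$;
\item $S$ commutes with restriction to Zariski open subsets;
\item $S(\xi)\subset\mu^{-1}(0)$ in the situation of Theorem \ref{B}(2);
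\item $S(\Fou_V\xi)=F_V(S(\xi))$ for every homogeneous distribution $\xi$ on a vector space $V$.
\end{enumerate}
\end{enumerate}
\end{maintheorem}

The variety $SS(\xi)$ has properties (a)--(d). So the conjecture of \cite{Aiz} fails as literally stated, and it cannot be repaired by enlarging $SS(\xi)$ while keeping these properties. Theorems \ref{A} and \ref{B} are the form in which it holds.

\subsection{The method and related work}
Even the statement that $I_z(\xi)$ is closed under addition needs an argument. The real product formulas for flows concatenate many short times, and in $F$ a sum of short times is short. Our main tool is an exact Weyl law (Theorem \ref{weyl}). For a suitable compact Lie ring $\fs$ of Hamiltonians on a ball in $F^{2n}$, it says that
\[
\dim\{\text{states of frequency $\lambda$ fixed by }\fs\}=|\lambda|^n\vol\{z:\ |\lambda f(z)|\le1\text{ for all }f\in\fs\}.
\]
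Hence two nested Lie rings have the same invariants exactly when they define the same subset of the ball. Theorems \ref{A} and \ref{C} come from the two directions of this equivalence. There is no restriction on $p$.

Several ingredients are borrowed. The transform $T_\lambda$ is an analog of the wave packet transform of C\'ordoba and Fefferman \cite{CF}. For fixed $\lambda$ it is the passage to the lattice model of the Heisenberg representation \cite{MVW}. The lift of a flow to $1$-jets is prequantization \cite{Kos}. The trace formula has the shape of Kirillov's character formula, and we use it as in Howe's orbit method for compact $p$-adic groups \cite{How}. The description of integral closure by inequalities comes from complex geometry \cite{LT}. The applications are modeled on \cite{Hor,Fef,RS}. The $p$-adic pseudodifferential calculus of \cite{Har,Bec} is of a different kind, since its symbols are complex valued.

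\subsection{Structure of the paper}
Section \ref{prel} fixes notation and introduces wave packets. Section \ref{inv} contains what we need on involutive ideals and on Lie rings of Hamiltonians. In section \ref{quant} we quantize flows and prove the Weyl law. Theorems \ref{A} and \ref{B} are proved in section \ref{prop}, Theorem \ref{C} in section \ref{conv}, and Theorem \ref{D} in section \ref{red}. The applications are in section \ref{app}.

\section{Notations and preliminaries}\label{prel}
\begin{itemize}
\item $F$ is a finite extension of $\Q_p$, with ring of integers $O$, maximal ideal $\fp=\varpi O$ and $|\varpi|=q^{-1}$, where $q=\#O/\fp$. Note that $|p|\le q^{-1}$ and $|j!|\ge|p|^{j-1}$ for $j\geq1$.
\item $F^m$ carries the maximum norm and the Haar measure with $\vol(O^m)=1$.
\item $\psi$ is an additive character of $F$, trivial on $O$ and non-trivial on $\varpi^{-1}O$.
\item $\Sc(X)$ is the space of locally constant compactly supported complex functions on $X$, and $\Sc^*(X)$ is its dual. We view locally integrable functions on $F^m$ as distributions.
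\item The Fourier transform is $\widehat h(v)=\int h(u)\psi(-u\cdot v)\,du$, and $\widehat\xi(h)=\xi(\widehat h)$. On $Y\times V$ we write $\Fou_V$ for the transform along $V$, and $F_V(y,v;\eta,v^*)=(y,-v^*;\eta,v)$. A distribution is \emph{homogeneous along $V$} if it is an eigenvector of all homotheties of $V$.
\item Points of $T^*F^n$ are written $z=(x,\eta)$. We put $H_f=f_\eta\cdot\partial_x-f_x\cdot\partial_\eta$ and $\{f,g\}=H_fg$.
\item $\cO_z$ is a Noetherian local ring. By Krull's theorem its ideals are closed under coefficientwise convergence of Taylor series.
\item ``For large $\lambda$'' means for all $\lambda\in F$ with $|\lambda|$ large enough.
\end{itemize}

\subsection{The wave front set}
We use the convention of \cite{Aiz}, which keeps the zero section. A point $(x_0,\eta_0)$ lies outside $WF(\xi)$ if it has a neighborhood $U\times U'$ with the following property: for each $h\in\Sc(U)$ and for large $\lambda$, the distribution $\xi$ kills $h(u)\psi(\lambda\eta\cdot u)$ for all $\eta\in U'$.

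\subsection{Wave packets}
Let $P=T^*F^n\times F$, with points $y=(z,s)=(x,\eta,s)$ and contact form $\theta=ds-\eta\cdot dx$. For $y,y'\in P$ and $w=(a,b)\in F^{2n}$ put
\[
c(y,y')=s'-s-\eta\cdot(x'-x),\qquad y\cdot w=(x+a,\ \eta+b,\ s+\eta\cdot a).
\]
Thus $c(y,y\cdot w)=0$. For $|\lambda|=q^k$ put $r=r_\lambda=q^{-\lfloor k/2\rfloor}$ and
\[
L=L_\lambda=\{(a,b):\ |a|\le r,\ |b|\le(|\lambda|r)^{-1}\}.
\]
The lattice $L$ has volume $|\lambda|^{-n}$ and lies between the balls of radii $r/q$ and $r$. Also $|p|r^2\le|\lambda|^{-1}$. We call the cosets of $L$ \emph{cells}.

\begin{definition}
The \emph{wave packet} at $y\in P$ is
\[
e_y(u)=e^\lambda_y(u)=\psi\bigl(\lambda(s+\eta\cdot(u-x))\bigr)\,\one_{|u-x|\le r}.
\]
We put $T_\lambda\xi(y)=\xi(e_y^\lambda)$. A function $\Phi$ on $P$ is \emph{$\lambda$-flat} if $\Phi(y')=\psi(\lambda c(y,y'))\Phi(y)$ whenever $y$ and $y'$ lie over the same cell. For a union of cells $E$, let $\cH_\lambda(E)$ be the space of $\lambda$-flat functions on $E\times F$.
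\end{definition}

If $\xi$ is defined only near $x_0$, then $T_\lambda\xi$ is still defined near the fiber over $x_0$ for large $\lambda$.

\begin{lemma}\label{packets}\leavevmode
\begin{enumerate}
\item $T_\lambda:\Sc^*(F^n)\to\cH_\lambda(F^{2n})$ is an isomorphism.
\item $z_0\notin WF(\xi)$ if and only if there is a neighborhood of $z_0$ over which $T_\lambda\xi$ vanishes for large $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over a single cell we have $e_{y'}=\psi(\lambda c(y,y'))e_y$. By Fourier series on each ball of radius $r$, choosing one packet over each cell gives an orthogonal basis of $\Sc(F^n)$. This proves (1).

Let $U,U'$ be balls. For $h\in\Sc(U)$ and large $\lambda$, the function $h(u)\psi(\lambda\eta\cdot u)$ is a linear combination of packets $e_{(x,\eta,0)}$ with $x\in U$. In the other direction, the indicator of a ball of radius $r$ in $U$ is a linear combination of the functions $\one_U(u)\psi(\lambda b\cdot u)$ with $|b|\le(|\lambda|r)^{-1}$. So for large $\lambda$ each packet over $U\times U'$ is a linear combination of the $\one_U(u)\psi(\lambda\eta\cdot u)$ with $\eta\in U'$. This proves (2).
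\end{proof}

\section{Involutive ideals}\label{inv}
Let $A=O[[x,\eta]]$ and $B=\fp^{2n}$. The ring $A$ is Noetherian, and it is compact for coefficientwise convergence. In particular its ideals are closed. Its elements are analytic functions on $B$, and their Taylor coefficients at any point of $B$ lie in $O$. Any finite set of germs at $z_0$ comes from $A[1/p]$ after a substitution $z=z_0+\eps z'$ with $\eps$ small.

Let $D$ be a vector field with coefficients in $\kappa A$, where $|\kappa|\le|p|^3$. For $j\ge1$ the operator $D^j/j!$ maps $A$ to $\kappa p^{2(j-1)}A$. Hence $\exp D$ converges. It is substitution by an isometry of $B$, the time one flow of $D$.

\subsection{Integrally closed ideals and conic ideals}
We believe that the complex analog of the next lemma is known, and recall it in connection with work of Kawai and Takei. We need it for $F$-points.

\begin{lemma}\label{closure}
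If $I\subset\cO_{z_0}$ is involutive, then so is $\bar I$.
\end{lemma}
\begin{proof}
Let $f=(f_1,\dots,f_m)$ generate $I$. We claim that any analytic vector field $D$ with $Df_i\in\bar I$ for all $i$ preserves $\bar I$. Applying this to $D=H_{f_i}$ gives $\{f_i,\bar I\}\subset\bar I$. The claim then applies to $D=H_g$ for every $g\in\bar I$, and the lemma follows.

To prove the claim, take $g\in\bar I$. Rescale the coordinates and multiply $f,g,D$ by constants. We may then assume that $f_i,g\in A$, that $D$ has coefficients in $p^3A$, and that $|g|\le C|f|$ and $|Df|\le C|f|$ on $B$. For $z\in B$ consider the vector valued power series
\[
G_z(t)=(f,g)(\exp(tD)z)=\sum_j t^j\,\frac{D^j(f,g)}{j!}(z).
\]
The components of all the $D^j(f,g)/j!$ generate an ideal of $A$, and those with $j\le N$ suffice, for some $N$. So the largest norm $M(z)$ of a coefficient of $G_z$ is attained with $j\le N$. It is enough to show that $M\le C'|f|$ on $B$.

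Suppose instead that $M(z_k)>k|f(z_k)|$ for a sequence $z_k$. Divide $G_{z_k}$ by a scalar of absolute value $M(z_k)$. A subsequence converges coefficientwise to a non-zero series $(f_\infty,g_\infty)$ with coefficients in $O$. The values and the derivatives converge at each $t\in\fp$. Hence $f_\infty(0)=0$, and on $\fp$ we have
\[
|g_\infty|\le C|f_\infty|,\qquad |f'_\infty|\le C|f_\infty|.
\]
By the first inequality $f_\infty\ne0$. Let $d\ge1$ be its order at $0$. Then $|f'_\infty(t)|/|f_\infty(t)|=|d/t|$ for small $t\ne0$, which contradicts the second inequality.
\end{proof}

\begin{lemma}\label{conic}
Let $z_0=(x_0,\eta_0)$ with $\eta_0\ne0$, and let $I\subset\cO_{z_0}$ be an ideal. Suppose that for each $f\in I$ the germ of $f(x,u\eta)$ lies in $I$ for all $u$ near $1$. Then $I$ is conic.
\end{lemma}
\begin{proof}
Choose coordinates $(w,\tau)$ centered at $z_0$ such that $w$ is homogeneous of degree $0$ and $1+\tau$ is homogeneous of degree $1$. Since $I$ is closed, differentiating in $u$ gives $\partial_\tau I\subset I$. So for $f\in I$ we have $f(w,0)=\sum(-\tau)^j\partial_\tau^jf/j!\in I$. Write $f=\sum f_j(w)\tau^j$. Applying the same formula to $\partial_\tau^jf$ gives $f_j\in I$. Finally, $f$ lies in the ideal generated by the $f_j$, since that ideal is closed too.
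\end{proof}

\subsection{Lie lattices}
\begin{definition}
Put $\fa=p^3A$. A \emph{Lie lattice} is a compact $O$-submodule $\fs\subset\fa$ such that $\{\fs,\fs\}\subset p^2\fs$.
\end{definition}

For example, $\fa$ is a Lie lattice, and so is $Of$ for any $f\in\fa$. The Leibniz rule gives the following source of examples, which includes $Af$.

\begin{lemma}\label{source}
Let $f_1,\dots,f_m\in A[1/p]$ satisfy $\{f_i,f_j\}=\sum_k c_{ij}^kf_k$ with $c_{ij}^k\in A[1/p]$. If $\delta f_i\in p^3A$ and $\delta c_{ij}^k\in p^2A$ for all $i,j,k$, then $\delta\sum Af_i$ is a Lie lattice.
\end{lemma}

The degree $m$ term of the Campbell--Hausdorff series is $p^{-(m-1)}$ times a Lie polynomial with coefficients in $\Z_p$ \cite[Ch.~II, \S8]{Bou}. On a Lie lattice it is therefore $p^{m-1}$ times an integral Lie polynomial in the bracket $p^{-2}\{\,,\}$. So the series converges to a product $f*g$ that makes $\fs$ a compact group, with inverse $f\mapsto-f$, and
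\begin{equation}\label{bch}
g*(f+f')\equiv g*f+f' \pmod{p^{j+1}\fs}\qquad(f,g\in\fs,\ f'\in p^j\fs).
\end{equation}

\begin{lemma}\label{haar}
Let $\fs$ be a Lie lattice.
\begin{enumerate}
\item The additive Haar measure of $\fs$ is invariant under $f\mapsto g*f$.
\item Suppose that $\fs=\fs_1+\dots+\fs_m$, where the $\fs_i$ are $O$-submodules. Then for every $N$ the group $(\fs,*)$ is generated by $\fs_1,\dots,\fs_m$ and $p^N\fs$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{bch}, the map descends to $\fs/p^{j+1}\fs$, where it commutes with translations by $p^j\fs/p^{j+1}\fs$. By Fubini's theorem and induction it preserves the Haar measure of each $\fs/p^j\fs$. Hence it preserves the Haar measure of their inverse limit $\fs$.

(2) Let $f\in p^j\fs$ and write $f=\sum f_i$ with $f_i\in p^j\fs_i$. By \eqref{bch}, $g=f_1*\dots*f_m$ is congruent to $f$ modulo $p^{j+1}\fs$, and $(-g)*f\in p^{j+1}\fs$. Now iterate.
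\end{proof}

\section{Quantization of Hamiltonian flows}\label{quant}
\subsection{The representation}
An analytic function $f(x,\eta)$ defines the vector field
\[
\Theta_f=H_f+(\eta\cdot f_\eta-f)\,\partial_s
\]
on $P$. It is the unique field that preserves $\theta$ and satisfies $\theta(\Theta_f)=-f$. It follows that $[\Theta_f,\Theta_g]=\Theta_{\{f,g\}}$. We write $\varphi_{tf}$ for its time $t$ flow. For a germ $f$ at $z$ the flow is defined over a neighborhood of $z$, for small $t$.

For $f\in\kappa A$ with $|\kappa|\le|p|^3$, the series $\exp\Theta_f$ converges on $A\oplus Os$. So $\varphi_f$ is defined on $B\times F$, preserves $\theta$, and has the form
\[
\varphi_f(z,s)=(z+G(z),\ s+S(z)),
\]
where $S$ and the components of $G=(G_1,G_2)$ lie in $\kappa A$.

\begin{lemma}\label{shift}
Let $f$ be as above, let $y\in B\times F$ and let $w\in B$. Suppose that $|\kappa||w|\le r/q$ and $|\kappa||w|^2\le|\lambda|^{-1}$. Then every $\lambda$-flat function takes the same value at $\varphi_f(y\cdot w)$ and at $\varphi_f(y)\cdot w$.
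\end{lemma}
\begin{proof}
Write $w=(a,b)$ and $(a',b')=G(z+w)-G(z)$. This vector has norm at most $|\kappa||w|$, so the two points lie over the same cell. Next,
\[
c\bigl(\varphi_f(y),\varphi_f(y\cdot w)\bigr)=S(z+w)-S(z)-G_2(z)\cdot a-(\eta+G_2(z))\cdot a'.
\]
This is a power series in $w$ with coefficients in $\kappa O$ and no constant term. It has no linear term either, because $\varphi_f^*\theta=\theta$. So its absolute value is at most $|\kappa||w|^2$. It differs from $c(\varphi_f(y)\cdot w,\varphi_f(y\cdot w))$ by $b\cdot a'$, which obeys the same bound.
\end{proof}

From now on $\lambda$ is so large that $\frac12L\subset B$. The lemma applies to all $f\in\fa$ and $w\in L$. Hence $\varphi_f$ permutes the cells in $B$, and
\[
\rho_\lambda(f)\Phi=\Phi\circ\varphi_f
\]
is an operator on the finite dimensional space $\cH_\lambda(B)$. By the Campbell--Hausdorff formula for $\exp\Theta_f\exp\Theta_g$, the map $\rho_\lambda$ is a representation of $(\fa,*)$, and
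\begin{equation}\label{conj}
\rho_\lambda(g)\rho_\lambda(f)\rho_\lambda(g)^{-1}=\rho_\lambda\bigl(\exp(H_g)f\bigr).
\end{equation}
It is continuous, since $\varphi_f(y)$ depends continuously on $f$. It is trivial on $p^N\fa$ for large $N$.

\subsection{The trace formula and the Weyl law}
\begin{theorem}\label{trace}
Let $f\in\fa$, and let $E\subset B$ be a union of cosets of $\frac12L_\lambda$ that is stable under $\varphi_f$. Then
\[
\tr\bigl(\rho_\lambda(f)\,|\,\cH_\lambda(E)\bigr)=|\lambda|^n\int_E\psi(-\lambda f(z))\,dz .
\]
\end{theorem}
\begin{proof}
The space $\cH_\lambda(E)$ is a sum of lines indexed by cells, and $\rho_\lambda(f)$ permutes these lines.

\emph{Step 1: the fixed cells.} For a coordinate function $z_k$ and $i\ge1$ we have
\begin{equation}\label{iter}
H_f^iz_k=\sum_l(H_fz_l)\,\partial_l(H_f^{i-1}z_k),\qquad H_f^{i-1}z_k\in p^{3(i-1)}A .
\end{equation}
Summing the exponential series gives
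\begin{equation}\label{disp}
G(z)=(1+M)H_f(z),
\end{equation}
where the matrix $M$ has entries in $pO$. Then $(1+M)L=L$. So the cell of $z$ is fixed if and only if $H_f(z)\in L$.

\emph{Step 2: the eigenvalue.} Let $H_f(z)\in L$ and let $y$ lie over $z$. The eigenvalue on the corresponding line is $\psi(\lambda c(y,\varphi_fy))$. Applying $\Theta_f$ to $c(y,y')$ as a function of $y'$ gives $(\eta'-\eta)\cdot H_fx'-f(z')$. Since $H_ff=0$, the exponential series and the Leibniz rule give
\[
c(y,\varphi_fy)=-f(z)+\sum_{j\ge2}\frac1{j!}\sum_{i=1}^{j-1}\binom{j-1}{i}(H_f^i\eta)(z)\cdot(H_f^{j-i}x)(z).
\]
By \eqref{iter}, a term with $j\ge3$ has absolute value at most $|p|^{3(j-2)-(j-1)}r^2\le|p|r^2\le|\lambda|^{-1}$. The term with $j=2$ is $-Q(z)$, where $Q=\frac12f_x\cdot f_\eta$. So the eigenvalue is
\begin{equation}\label{eigen}
\psi\bigl(-\lambda(f(z)+Q(z))\bigr).
\end{equation}
Thus the trace is $|\lambda|^n$ times the integral of \eqref{eigen} over $\{z\in E: H_f(z)\in L\}$.

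\emph{Step 3: stationary phase.} Let $w\in\frac12L$, so that $|w|\le r/|p|$. By Taylor's formula,
\[
f(z+w)\equiv f(z)+d_zf(w)\pmod{\lambda^{-1}O},\qquad H_f(z+w)\equiv H_f(z)\pmod{2L}.
\]
So the conditions $H_f\in L$ and $H_f\in2L$ each define a union of cosets of $\frac12L$. On a coset where $H_f\in L$ the function $\psi(\lambda Q)$ is constant, and it equals $1$ if $H_f\in2L$. The character $w\mapsto\psi(\lambda\,d_zf(w))$ of $\frac12L$ is trivial exactly when $H_f(z)\in2L$. Therefore the integral in Step 2 and the integral in the theorem are both equal to the integral of $\psi(-\lambda f)$ over $\{z\in E:H_f(z)\in2L\}$.
\end{proof}

\begin{definition}
The \emph{tube} of a Lie lattice $\fs$ is $Z_\lambda(\fs)=\{z\in B:\ |\lambda f(z)|\le1\text{ for all }f\in\fs\}$.
\end{definition}

\begin{theorem}[Weyl law]\label{weyl}
Let $\fs$ be a Lie lattice, and let $E\subset B$ be an $\fs$-stable union of cosets of $\frac12L_\lambda$. Then
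\[
\dim\cH_\lambda(E)^{\fs}=|\lambda|^n\vol\bigl(Z_\lambda(\fs)\cap E\bigr).
\]
\end{theorem}
\begin{proof}
Let $df$ be the additive Haar probability measure on $\fs$. By Lemma \ref{haar}(1), $\int_\fs\rho_\lambda(f)\,df$ is a projection onto the invariants. By Theorem \ref{trace} its trace is
\[
|\lambda|^n\int_E\int_\fs\psi(-\lambda f(z))\,df\,dz .
\]
Since $\fs$ is an $O$-module, the inner integral is the indicator function of the tube.
\end{proof}

Tubes are open and closed. So we obtain the following criterion.

\begin{corollary}\label{tubes}
Let $\fs\subset\ft$ be Lie lattices that preserve $E$. They have the same invariants in $\cH_\lambda(E)$ if and only if $Z_\lambda(\fs)\cap E=Z_\lambda(\ft)\cap E$.
\end{corollary}

\subsection{Other balls}\label{rescale}
Let $z_0=(x_0,\eta_0)$ and $\eps\in F^\times$. Consider the map
\[
\iota(x,\eta,s)=(x_0+\eps x,\ \eta_0+\eps\eta,\ \eps^2s+\eps\,\eta_0\cdot x).
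\]
It multiplies $\theta$ and $c$ by $\eps^2$, and $\iota(y\cdot w)=\iota(y)\cdot\eps w$. It pulls $\lambda$-flat functions back to $\eps^2\lambda$-flat functions, and $\Theta_f$ back to $\Theta_{\eps^{-2}f\circ\iota}$. Hence everything above holds with $B,A,\fa$ replaced by
\[
B(\eps)=z_0+\eps B,\qquad A(\eps)=O[[(z-z_0)/\eps]],\qquad\fa(\eps)=\eps^2p^3A(\eps).
\]
By \emph{rescaling} we mean choosing a small $\eps$ and identifying $B(\eps)$ with $B$ in this way.

\section{Properties of the characteristic ideal}\label{prop}
It is convenient to let the distribution depend on $\lambda$. A single distribution is viewed as a constant family.

\begin{definition}\label{def:I}
Let $\xi=(\xi_\lambda)$ be a family of distributions on an open subset $X\subset F^n$. Let $z\in T^*X$ and $0<\alpha\le1$. A germ $f\in\cO_z$ belongs to $I^\alpha_z(\xi)$ if there are a neighborhood $U$ of $z$ and numbers $\delta,R>0$ such that
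\[
(T_\lambda\xi_\lambda)\circ\varphi_{tf}=T_\lambda\xi_\lambda\ \text{ on }U\times F\qquad\text{whenever }|\lambda|\ge R\text{ and }|t|\le\delta|\lambda|^{\alpha-1}.
\]
The \emph{characteristic ideal} is $I_z(\xi)=I^1_z(\xi)$.
\end{definition}

\subsection{Involutivity}
Let $A'=A[[u_1,\dots,u_d]]$, where the $u_i$ are constants for the Poisson bracket. These parameters are needed only for $\alpha<1$.

\begin{proposition}[Key proposition]\label{key}
Suppose that $\Phi_\lambda\in\cH_\lambda(B)$ and $u_\lambda\in\fp^d$ are given for large $\lambda$. For $f\in A'[1/p]$ write $f_\lambda=f(\cdot,u_\lambda)$. Let $J$ be the set of $f$ for which there is $\delta\in F^\times$ such that $\delta f\in p^3A'$ and $\delta Of_\lambda$ fixes $\Phi_\lambda$ for large $\lambda$.
\begin{enumerate}
\item Suppose that $f_1,\dots,f_m\in J$ generate an involutive ideal of $A'[1/p]$. If $\delta$ is small enough, then for large $\lambda$ the module $\delta\sum Af_{i,\lambda}$ is a Lie lattice that fixes $\Phi_\lambda$.
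\item $J$ is an involutive ideal of $A'[1/p]$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Lemma \ref{source}, the module is a Lie lattice for all small $\delta$, uniformly in $\lambda$. The Lie lattices $\delta Of_{i,\lambda}\subset\delta Af_{i,\lambda}$ have the same tube. The first one fixes $\Phi_\lambda$, so by Corollary \ref{tubes} the second one does too. By Lemma \ref{haar}(2), the sum over $i$ fixes $\Phi_\lambda$.

(2) Let $J'$ be the ideal generated by $J$, and let $g\in J$. By \eqref{conj}, for small $t$ the automorphism $\exp(tH_g)$ maps $J$ to $J$, and hence $J'$ to $J'$. Since $J'$ is $p$-adically closed, differentiating at $t=0$ gives $\{g,J'\}\subset J'$. So $J'$ is involutive. By the Noetherian property it is generated by finitely many elements of $J$. Part (1), applied to these elements, shows that $J'\subset J$.
\end{proof}

\begin{theorem}\label{main}
Let $\xi$ and $z$ be as in Definition \ref{def:I}.
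\begin{enumerate}
\item Each $I_z^\alpha(\xi)$ is an ideal, and $\{I_z^\alpha(\xi),I_z^\beta(\xi)\}\subset I_z^{\alpha+\beta-1}(\xi)$ whenever $\alpha+\beta>1$.
\item $I_z(\xi)$ is involutive and integrally closed.
\item For a single distribution $\xi$, the ideal $I^\alpha_z(\xi)$ is proper if and only if $z\in WF(\xi)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Each assertion involves finitely many germs at a time. After rescaling, they lie in $A[1/p]$ and the neighborhoods in Definition \ref{def:I} contain $B$. Apply Proposition \ref{key} to the functions $T_\lambda\xi_\lambda$, with two parameters $u,v$. Choose their values so that $|u_\lambda|$ and $|v_\lambda|$ are within constant factors of $|\lambda|^{\alpha-1}$ and $|\lambda|^{\beta-1}$. The defining conditions for $f\in I^\alpha_z$, $g\in I^\beta_z$ and $h\in I_z^{\alpha+\beta-1}$, with $U=B$, then read $uf\in J$, $vg\in J$ and $uvh\in J$. The assertions follow because $J$ is an involutive ideal.

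(2) By (1), $I=I_z(\xi)$ is involutive. By Lemma \ref{closure}, so is $\bar I$. Write $I=(f_1,\dots,f_m)$ and $\bar I=(f_1,\dots,f_m,g_1,\dots,g_l)$. After rescaling, both lists generate involutive ideals of $A[1/p]$, and the $f_i$ satisfy Definition \ref{def:I} with $U=B$. After multiplying the $g_j$ by constants, we may also assume that $|g_j|\le\max|f_i|$ on $B$. For small $\delta$, the Lie lattices
\[
\fs=\delta\sum Af_i\quad\subset\quad\ft=\fs+\delta\sum Ag_j
\]
then have the same tubes. By Proposition \ref{key}(1), $\fs$ fixes $T_\lambda\xi_\lambda$ for large $\lambda$. By Corollary \ref{tubes}, so does $\ft$. Hence $g_j\in I$.

(3) The time $t$ flow of the function $1$ multiplies a $\lambda$-flat function by $\psi(-\lambda t)$. Since $\alpha>0$, for large $\lambda$ this factor differs from $1$ for some allowed $t$. So $1\in I_z^\alpha(\xi)$ if and only if $T_\lambda\xi$ vanishes near $z$ for large $\lambda$. Now use Lemma \ref{packets}(2).
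\end{proof}

\subsection{Changes of coordinates, symmetries and Fourier transform}
A \emph{window} is a family $g=(g_\lambda)$ in $\Sc(F^n)$ with the following property. For some $N\ge0$ and large $\lambda$, the function $g_\lambda$ is supported in $|u|\le q^Nr_\lambda$ and is invariant under translations by $|u|\le q^{-N}r_\lambda$. Put
\[
e_{y,g}(u)=\psi\bigl(\lambda(s+\eta\cdot(u-x))\bigr)\,g_\lambda(u-x).
\]

\begin{lemma}\label{window}
Let $U'$ and $U$ be neighborhoods of $z'$ and $z$. Let $\gamma:U'\times F\to U\times F$ be an analytic isomorphism that preserves $\theta$, commutes with shifts in $s$, and takes the fiber over $z'$ to the fiber over $z$. Let $\xi,\xi'$ be families and $g$ a window such that
\[
\xi'_\lambda(e_y)=\xi_\lambda(e_{\gamma(y),g})
\]
for $y\in U'\times F$ and large $\lambda$. If $f\in I^\alpha_z(\xi)$, then $f\circ\gamma\in I^\alpha_{z'}(\xi')$.
\end{lemma}
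\begin{proof}
The function $g_\lambda$ is a linear combination of packets $e_{(w,0)}$ with $|w|\le q^Nr$, and $e_{y,g}$ is the same combination of the packets $e_{y\cdot w}$. For $t$ small, independently of $\lambda$, Lemma \ref{shift} applies to $tf$ and to all these $w$. So, after decreasing $U$ and $\delta$ in Definition \ref{def:I}, we get
\[
T_\lambda\xi_\lambda(\varphi_{tf}(y)\cdot w)=T_\lambda\xi_\lambda(\varphi_{tf}(y\cdot w))=T_\lambda\xi_\lambda(y\cdot w).
\]
Thus $y\mapsto\xi_\lambda(e_{y,g})$ is $\varphi_{tf}$-invariant. It remains to note that $\gamma$ carries $\Theta_{f\circ\gamma}$ to $\Theta_f$.
\end{proof}

\begin{proposition}\label{coord}
The ideals $I^\alpha_z(\xi)$ do not depend on the choice of coordinates.
\end{proposition}
\begin{proof}
Let $\kappa$ be a local analytic isomorphism at $x_0$, let $\xi'=\kappa_*\xi$ and let $z'=(\kappa(x_0),\eta_0)$. Put $\gamma(\kappa(x),\eta,s)=(x,\eta\circ d_x\kappa,s)$. This map preserves $\theta$. Let $Q$ be the quadratic term of the Taylor series of $\eta_0\cdot\kappa$ at $x_0$. Given $\sigma>0$, for $(x,\eta)$ near $(x_0,\eta_0)$ and small $v$ we have
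\begin{gather*}
|\kappa(x+v)-\kappa(x)|=|d_{x_0}\kappa(v)|,\\
\bigl|\eta\cdot(\kappa(x+v)-\kappa(x)-d_x\kappa(v))-Q(v)\bigr|\le\sigma|v|^2.
\end{gather*}
Taking $\sigma$ small, we get $e_y\circ\kappa=e_{\gamma(y),g}$ for $y$ over a neighborhood of $z'$ and large $\lambda$. Here $g_\lambda(v)=\psi(\lambda Q(v))\one_{|d_{x_0}\kappa(v)|\le r}$, which is a window. Lemma \ref{window} gives one inclusion, and the same argument for $\kappa^{-1}$ gives the other.
\end{proof}

Theorem \ref{main} and Proposition \ref{coord} prove Theorem \ref{A}. We now show that the usual equations satisfied by a distribution belong to its characteristic ideal.

\begin{proposition}\label{eqs}\leavevmode
\begin{enumerate}
\item If an analytic function $f(x)$ vanishes on $\Supp\xi_\lambda$ near $x_0$ for all $\lambda$, then $f\in I_z(\xi)$ for every $z$ over $x_0$.
\item Let $v$ be an analytic vector field near $x_0$, with flow $\kappa_t$ and symbol $f=\eta\cdot v(x)$. If $\xi$ is $\kappa_t$-invariant in a fixed neighborhood of $x_0$ for all small $t$, then $f\in I_z(\xi)$ for every $z$ over $x_0$. Conversely, this invariance holds if $f\in I_{(x_0,0)}(\xi)$.
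\item Let $\zeta\in\Sc^*(Y\times V)$, and let $f$ be analytic along $Y$ and a homogeneous polynomial along $V$. If $f$ vanishes on $\Supp\zeta$, then $f\circ F_V^{-1}\in I_z(\Fou_V\zeta)$ for every $z$. If $\zeta$ is homogeneous along $V$, then $F_V$ identifies the characteristic ideals of $\zeta$ and $\Fou_V\zeta$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We have $\varphi_{tf}(y)=(x,\eta-t\,d_xf,s-tf(x))$. For small $t$, Taylor's formula gives $e_{\varphi_{tf}(y)}=\psi(-\lambda tf)\,e_y$. The locally constant function $\psi(-\lambda tf)$ equals $1$ on the support of $\xi_\lambda$.

(2) We have $\varphi_{tf}(y)=(\kappa_t(x),\eta\circ(d_x\kappa_t)^{-1},s)$. For small $t$ the map $\kappa_t$ is an isometry near $x_0$, and
\[
|\kappa_t(u)-\kappa_t(x)-d_x\kappa_t(u-x)|\le C|t||u-x|^2 .
\]
Hence $e_{\varphi_{tf}(y)}\circ\kappa_t=e_y$ for small $t$ and bounded $\eta$. This gives the first assertion. It also gives the converse, since the packets with $\eta=0$, $s=0$ and large $\lambda$ span the test functions near $x_0$.

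(3) Write $x=(x',x'')$ and $\eta=(\eta',\eta'')$ on $T^*(Y\times V^*)$. The map
\[
\gamma(x',x'';\eta',\eta'';s)=(x',\eta'';\ \eta',-x'';\ s-\eta''\cdot x'')
\]
lifts $F_V^{-1}$ and preserves $\theta$. A direct computation of the partial Fourier transform gives $\widehat{e_y}(u',\lambda v)=e_{\gamma(y),g}(u',v)$, where
\[
g_\lambda(u',v)=r^{\dim V}\,\one_{|u'|\le r}\,\one_{|v|\le(|\lambda|r)^{-1}} .
\]
So $(\Fou_V\zeta)(e_y)=\zeta_\lambda(e_{\gamma(y),g})$, where $\zeta_\lambda(h)=\zeta(h(u',v/\lambda))$. If $f$ vanishes on $\Supp\zeta$, then it vanishes on every $\Supp\zeta_\lambda$, and we apply (1) and Lemma \ref{window}. If $\zeta$ is homogeneous, then $\zeta_\lambda$ is a non-zero multiple of $\zeta$. Lemma \ref{window} then gives one inclusion, and Fourier inversion gives the other.
\end{proof}

\subsection{The characteristic scheme}
\begin{definition}
Let $X$ be a smooth $F$-variety and $\xi\in\Sc^*(X(F))$. Consider the coherent ideal sheaves on $T^*X$ whose stalk at each $z\in T^*X(F)$ maps into $I_z(\xi)$. They are closed under sums, so there is a largest one, $\mathcal J(\xi)$. The \emph{characteristic scheme} $\Ch(\xi)$ is the closed subscheme that it defines.
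\end{definition}

\begin{proof}[Proof of Theorem \ref{B}]
At the points of $WF(\xi)$ the ideal $I_z(\xi)$ is proper. Hence $SS(\xi)\subset\Ch(\xi)$. The inclusions in (1), (2) and (3) follow from the corresponding parts of Proposition \ref{eqs}, and so does the equality in (3). For (2), note that the flow of an element of the Lie algebra of $G$ is given, for small times, by elements of $G(F)$. The projection in (1) is onto because $WF(\xi)$ contains $\Supp\xi\times\{0\}$.

For (4), local generators of $\mathcal J(\xi)$ and their brackets generate a coherent ideal sheaf. By Theorem \ref{A} its stalks map into the ideals $I_z(\xi)$. By maximality it equals $\mathcal J(\xi)$.
\end{proof}

In particular, every component along which $\Ch(\xi)$ is generically reduced is a coisotropic variety.

\section{The converse theorem}\label{conv}
For $u\in O^\times$ put $m_u(x,\eta,s)=(x,u\eta,us)$. Then $e_y^{u\lambda}=e^\lambda_{m_u(y)}$, so
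\begin{equation}\label{scale}
T_{u\lambda}\xi=T_\lambda\xi\circ m_u .
\end{equation}
Since $m_u^*\theta=u\theta$, the map $m_u$ carries $\Theta_{u^{-1}f\circ m_u}$ to $\Theta_f$. If $f\in I_z(\xi)$, then $f\in I_{m_uz}(\xi)$ for $u$ near $1$, and hence $f\circ m_u\in I_z(\xi)$. By Lemma \ref{conic}, $I_z(\xi)$ is conic outside the zero section. Together with Theorem \ref{A}, this proves that the conditions in Theorem \ref{C} are necessary. The next theorem shows that they are sufficient.

\begin{theorem}\label{realize}
Let $z_0=(x_0,\eta_0)$ with $\eta_0\ne0$, and let $I\subset\cO_{z_0}$ be a conic involutive ideal. Then there is a distribution $\xi$, supported in an arbitrarily small ball around $x_0$, with $I_{z_0}(\xi)=\bar I$.
\end{theorem}
\begin{proof}
For the unit ideal take $\xi=0$. Otherwise let $f_1,\dots,f_m$ be generators of $I$ that are homogeneous of degree $0$. They vanish at $z_0$. We use the notation of subsection \ref{rescale}.

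\emph{Step 1: the construction.} Choose $\eps$ so small that, on $B_0=B(\eps)$, the following hold: $|\eta|=|\eta_0|$; the $f_i$ generate an involutive ideal of $A(\eps)[1/p]$; and $f_i\circ m_u=f_i$ whenever $m_uB_0=B_0$. Choose $\delta\ne0$ such that $\fs=\delta\sum A(\eps)f_i$ is a Lie lattice on $B_0$.

For large $j$ put $\lambda_j=\varpi^{-j}$ and $W_j=\cH_{\lambda_j}(B_0)^\fs$. The values of $\psi$ are roots of unity, so $W_j$ has a basis of $\overline\Q$-valued functions. Let $\Phi_j$ be a combination of this basis whose coefficients are linearly independent over $\overline\Q$. Then
\begin{equation}\label{generic}
\Phi_j(y)=\Phi_j(y')\quad\Longrightarrow\quad\Phi(y)=\Phi(y')\ \text{ for all }\Phi\in W_j .
\end{equation}
Extend $\Phi_j$ by zero and put $\xi_j=T_{\lambda_j}^{-1}\Phi_j$. This is a linear combination of the complex conjugates of packets $e_y^{\lambda_j}$ over $B_0$.

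For large $\lambda$, the Fourier transform of a packet $e_y^\lambda$ over $B_0$ is supported on the sphere of radius $|\lambda||\eta_0|$. By Plancherel's formula, each test function is therefore killed by almost all $\xi_j$, so $\xi=\sum_j\xi_j$ is a distribution. For the same reason, and by \eqref{scale},
\[
T_{u\lambda_j}\xi=\Phi_j\circ m_u\quad\text{over }B_0\qquad(u\in O^\times).
\]
If $m_uB_0\ne B_0$, then these two balls are disjoint and this function vanishes over $B_0$. If $m_uB_0=B_0$, then it is fixed by $\delta Of_i$. Hence $I\subset I_{z_0}(\xi)$, and Theorem \ref{A} gives $\bar I\subset I_{z_0}(\xi)$.

\emph{Step 2: a smaller ball.} Extend $f_1,\dots,f_m$ to a finite set of generators of $I_{z_0}(\xi)$. Choose $B_1=B(\eps_1)\subset B_0$ so small that these generators satisfy Definition \ref{def:I} with $U=B_1$ and generate an involutive ideal $J$ of $A(\eps_1)[1/p]$. The ideal $J\cap A(\eps_1)$ is finitely generated. So by Proposition \ref{key}(1) there is a non-zero $\delta_1\in p^3\eps_1^2O$ such that
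\[
\fr=\delta_1\bigl(J\cap A(\eps_1)\bigr)
\]
fixes the restriction of $\Phi_j$ to $B_1$ for all large $j$. Put
\[
E=z_0+p^3\eps_1O^{2n},\qquad\fs_E=\{f\in\fs:\ H_f(z_0)\in p^3\eps_1O^{2n}\}.
\]
The group $\fs$ acts on $B_0$ by isometries, so it permutes the translates of $E$ in $B_0$. By \eqref{disp}, the stabilizer of $E$ is $\fs_E$. Hence restriction maps $W_j$ onto $\cH_{\lambda_j}(E)^{\fs_E}$ for large $j$.

\emph{Step 3: $\fs_E$ and $\ft=\fs_E+\fr$ are Lie lattices on $B_1$.} An element of $\fs_E$ has no constant term at $z_0$. Its linear term lies in $\fa(\eps_1)$ by the definition of $\fs_E$. Its higher terms lie in $\fa(\eps_1)$ because $|\eps_1|\le|\eps|$. So $\fs_E\subset\fa(\eps_1)$, and $\ft$ is a compact submodule of $J\cap\fa(\eps_1)$. For $f,g\in\fs_E$ we have $\{f,g\}\in p^2\fs\cap p^3\fa(\eps_1)\subset p^2\fs_E$. Also
\[
\{\ft,\fr\}\subset J\cap p^3\delta_1A(\eps_1)=p^3\fr .
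\]
This proves the claim. Both lattices preserve $E$, since all of $\fa(\eps_1)$ does.

\emph{Step 4: comparing tubes.} By \eqref{generic} and Step 2, $\fr$ fixes every element of $\cH_{\lambda_j}(E)^{\fs_E}$ for large $j$. By Lemma \ref{haar}(2), so does $\ft$. By Corollary \ref{tubes}, the tubes of $\fs_E$ and $\ft$ agree in $E$. Therefore, for $z\in E$, $g\in\fr$ and all large $j$,
\[
\max_i|\delta f_i(z)|\le q^{-j}\quad\Longrightarrow\quad|g(z)|\le q^{-j}.
\]
Since the $f_i$ vanish at $z_0$, this gives $|g|\le\max|\delta f_i|$ near $z_0$. The germs of the elements of $\fr$ generate $I_{z_0}(\xi)$, so $I_{z_0}(\xi)\subset\bar I$.
\end{proof}

\section{Reduced singular supports}\label{red}
In this section we prove Theorem \ref{D}. Fix a ramified unitary character $\chi$ of $F^\times$, with conductor $1+\fp^c$, $c\ge1$. Let $\chi_i$ be $\chi$ times the indicator of $\{|u|=q^i\}$. We use the standard evaluation of Gauss sums: $\widehat{\chi_i}$ is a non-zero multiple of $\chi^{-1}$ times the indicator of $\{|u^*|=q^{c-i}\}$.

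\subsection{The threshold $1/2$}
\begin{proof}[Proof of Theorem \ref{D}(1)]
Let $f,g$ be local sections of the ideal of $SS(\xi)$. At each point $z$ of the given dense set, Theorem \ref{main} shows that $\{f,g\}$ lies in the proper ideal $I_z^{2\alpha-1}(\xi)$. So $\{f,g\}$ vanishes at these points, and hence on $SS(\xi)$.

For $\alpha=1/2$ consider the following function on $F^2$:
\[
\xi(x,u)=\chi(u)\,\one_{|x|^2\le|u|}=\sum_i\chi_i(u)\,\one_{|x|^2\le q^i}.
\]
It is locally constant outside the origin, and its support has non-empty interior. The Fourier transform of the $i$-th term is supported where $|x^*|^2\le|u^*|=q^{c-i}$.

Let $(x,u;x^*,u^*)$ be near a non-zero covector at the origin, and let $\lambda$ be large. Suppose that a packet over this point pairs non-trivially with the $i$-th term. Comparing the supports of the Fourier transforms shows that $q^{-i}$ is within a constant factor of $|\lambda|$, and that $|x^*|\le C|\lambda|^{-1/2}$. Comparing the supports of the functions then gives $|x|,|u|\le C|\lambda|^{-1/2}$.

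So over the origin $WF(\xi)$ lies in the line $\ell=\{x=u=x^*=0\}$. It contains $\ell(F)$, since $\xi(\one_U\psi(\lambda u))\ne0$ for every ball $U$ around the origin and large $\lambda$. Thus $SS(\xi)$ is the union of the zero section and $\ell$. It is not coisotropic, since $\dim\ell<2$.

On the other hand, let $f$ be one of $x,u,x^*$, and let $|t|\le\delta|\lambda|^{-1/2}$ with $\delta$ small. Near a point of $\ell(F)\setminus0$ the flow $\varphi_{tf}$ fixes every cell. By \eqref{eigen} and the bounds above, it acts trivially on the cells where $T_\lambda\xi\ne0$. So the ideal of $\ell$ lies in $I_z^{1/2}(\xi)$ there. At the points of the zero section outside the origin, $x^*,u^*\in I_z(\xi)$ by Proposition \ref{eqs}(2). Hence the hypothesis holds with $\alpha=1/2$.
\end{proof}

\subsection{There is no reduced theory}
\begin{proof}[Proof of Theorem \ref{D}(2)]
Suppose that $S$ is such a rule. Let $T$ be the norm one torus of the unramified quadratic extension of $F$. An integral basis gives an action of $T$ on $F^2$ with $T(F)\subset GL_2(O)$. On $V=F^2\times F\times F$ consider the homogeneous distribution
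\[
\xi(x,u,w)=\chi(uw)\,\one_{|x|^2\le|uw|}=\sum_{i,j}\chi_i(u)\chi_j(w)\,\one_{|x|^2\le q^{i+j}} .
\]
Let $(x^*,u^*,w^*)$ be the dual coordinates, and let $\Omega=\{wu^*\ne0\}\subset T^*V$. Call a quadratic form $Q$ on $F^2$ \emph{small} if its coefficients lie in $\fp^c$.

For small $Q$, the automorphism $u\mapsto u+Q(x)/w$ of $\{w\ne0\}$ preserves $\xi$. Indeed, where $\xi\neq0$ it multiplies $u$ by an element of $1+\fp^c$, and so does its inverse. Hence on $\{w\ne0\}$ the distribution $\xi$ is invariant under the $F$-points of $T$ and of the conjugate of $T$ by this automorphism. Let $R$ be the vector field generating $T$. The generator of the conjugate differs from $R$ by $\pm(RQ)(x)w^{-1}\partial_u$. By (b) and (c), $RQ$ vanishes on $S(\xi)\cap\Omega$.

Small forms span all quadratic forms. Over $\overline F$ there are linear coordinates $\zeta,\zeta'$ in which $R$ is a non-zero multiple of $\zeta\partial_\zeta-\zeta'\partial_{\zeta'}$. So the span of the $RQ$ contains $\zeta^2$ and $\zeta'^2$. We conclude that $x=0$ on $S(\xi)\cap\Omega$.

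Now $\widehat\xi$ is the sum of the Fourier transforms of the terms above. Each of them is a multiple of $\chi^{-1}(u^*w^*)$ times the indicator of the set
\[
|u^*|=q^{c-i},\qquad|w^*|=q^{c-j},\qquad|x^*|\le q^{-\lfloor(i+j)/2\rfloor}.
\]
On this set $|x^*|^2\le|u^*w^*|$. So on $\{u^*\ne0\}$ the distribution $\widehat\xi$ is invariant under $T(F)$, and under $w^*\mapsto w^*+Q(x^*)/u^*$ for small $Q$. The same argument, together with (d), gives $x^*=0$ on $S(\xi)\cap\Omega$.

Since $\{x_1^*,x_1\}=1$ and $S(\xi)$ is reduced and coisotropic, $S(\xi)\cap\Omega$ is empty. But $\xi(\one_U\psi(\lambda u))\ne0$ for every small ball $U$ around $(0,0,1)$ and large $\lambda$. So the covector $du$ at $(0,0,1)$ lies in $WF(\xi)\cap\Omega$. This contradicts (a).
\end{proof}

\section{Applications}\label{app}
\subsection{Propagation, the bracket criterion and Bernstein's inequality}

\begin{corollary}[Propagation of singularities]
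If $f\in I_z(\xi)$, then near $z$ the set $WF(\xi)$ is invariant under the flow of $H_f$ for small times.
\end{corollary}
\begin{proof}
Near $z$ the flow preserves the support of $T_\lambda\xi$ for large $\lambda$. Apply Lemma \ref{packets}(2).
\end{proof}

For functions vanishing on $\Supp\xi$, this is the local form of the invariance under conormal shifts on which \cite{Aiz} is based. By Theorem \ref{A} it now holds for all iterated brackets of the equations of $\xi$, and for every function bounded by finitely many of them.

\begin{corollary}[Bracket criterion and Nullstellensatz]
Let $z$ lie outside the zero section, and let $f_1,\dots,f_m\in\cO_z$ be homogeneous in $\eta$ of integer degrees. Let $J$ be the ideal generated by the $f_i$ and their iterated brackets. Call $\xi$ a solution if all $f_i$ lie in $I_z(\xi)$.
\begin{enumerate}
\item There is a solution with $z\in WF(\xi)$ if and only if the $f_i$ and all their iterated brackets vanish at $z$.
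\item A germ $g$ lies in $I_z(\xi)$ for every solution $\xi$ if and only if $g\in\bar J$.
\end{enumerate}
\end{corollary}
\begin{proof}
The ideal $J$ is conic and involutive. By Theorem \ref{A}, every solution satisfies $\bar J\subset I_z(\xi)$. By Theorem \ref{realize}, equality holds for some solution. Finally, $\bar J$ is proper if and only if $J$ is.
\end{proof}

\begin{corollary}[Bernstein's inequality]
Let $n=\dim X$, let $z\in WF(\xi)$ and write $I_z(\xi)=(f_1,\dots,f_m)$. For every small neighborhood $U$ of $z$ there is $C>0$ such that
\[
\vol\{z'\in U:\ \max|f_i(z')|\le t\}\ge Ct^n\qquad(0<t<1).
\]
\end{corollary}
\begin{proof}
After rescaling, $\fs=\delta\sum Af_i$ is a Lie lattice on a ball in $U$. Its tube $\{\max|f_i|\le|\delta\lambda|^{-1}\}$ is open and contains $z$. By Theorem \ref{weyl}, $|\lambda|^n$ times the volume of the tube is a positive integer for large $\lambda$.
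\end{proof}

For the ideal of a submanifold this says that the codimension is at most $n$. In general it says that the $F$-analytic log canonical threshold of $I_z(\xi)$ is at most $n$.

\subsection{Symmetries forced by support conditions}
Suppose that a distribution and its Fourier transform are both supported on the zero set of a non-degenerate quadratic form. The Weil representation then shows that the distribution is homogeneous under squares of scalars, see \cite{RS}. In particular it is invariant under the flow of the Euler field for small times. This last conclusion extends to equations of any degree. Its statement involves no microlocal notions.

\begin{corollary}
Let $\xi\in\Sc^*(F^n)$. Suppose that a polynomial $f$ vanishes on $\Supp\xi$, and that a homogeneous polynomial $g$ of degree $d\ge1$ vanishes on $\Supp\widehat\xi$. Then every point of $F^n$ has a neighborhood in which $\xi$ is invariant, for all small times, under the flow of the vector field
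\[
v=\sum_i\frac{\partial g}{\partial\eta_i}(d_xf)\,\frac{\partial}{\partial x_i}.
\]
\end{corollary}
\begin{proof}
By Proposition \ref{eqs}, $f(x)$ and $g(\eta)$ lie in $I_{(x_0,0)}(\xi)$ for every $x_0$. By Theorem \ref{A}, so does
\[
H_f^{d-1}g=(-1)^{d-1}(d-1)!\ \eta\cdot v(x).
\]
Now apply the converse in Proposition \ref{eqs}(2).
\end{proof}

For example, if $\xi$ and $\widehat\xi$ are both supported on the Fermat cubic, then $\xi$ is locally invariant under the flow of $\sum x_i^4\,\partial/\partial x_i$. The same proof applies to any number of equations, and to any vector field whose symbol lies in the integral closure at $(x_0,0)$ of the ideal generated by the equations and their iterated brackets.

\end{document}
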